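\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\jj}{\mathcal{J}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\nklt}{Nklt}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\title{\bf Uniform bounds for pluricanonical embeddings of ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that $5K_X$ is base point free and $10K_X$ is very ample on every compact complex hyperbolic manifold $X$, in every dimension. We assume nothing about the injectivity radius or about arithmeticity. For a smooth toroidal compactification $(X,D)$ the same constants work for $K_X+D$, with very ampleness understood modulo $D$.
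\end{abstract}
\maketitle

\section{Introduction}
Let $n\geq 2$ and let $\Gamma\subset\PU(n,1)$ be a torsion-free lattice whose parabolic elements, if there are any, are unipotent. The quotient $\Gamma\backslash\bb^n$ of the unit ball has a smooth projective toroidal compactification $X$, whose boundary $D$ is a disjoint union of abelian varieties, see \cite{AMRT} and \cite{Mok}. We call $(X,D)$ a \emph{compactified ball quotient}. The compact case is $D=0$. Large multiples of $K_X+D$ embed $X\setminus D$ in projective space, and it is a classical problem to say how large they must be. We consider the following form of this problem.

\begin{question}\label{q}
Is there an integer $m$, independent of both $\Gamma$ and $n$, such that $|m(K_X+D)|$ embeds $X\setminus D$ for every compactified ball quotient?
\end{question}

Small multiples are known to suffice under geometric hypotheses. In the compact case Hwang and To \cite{HT} bounded the Seshadri constants of $K_X$ in terms of the injectivity radius, so that $2K_X$ is very ample when this radius is large. Memariansorkhabi \cite{Mem} obtained results of this kind for quotients with cusps whose systole exceeds an explicit function of $n$. For the bicanonical map in dimension two see Yeung \cite{Yeu}. Without such hypotheses the bounds in the literature grow with the dimension.

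\begin{theorem}[G. Di Cerbo and L. F. Di Cerbo \cite{DD}]\label{dd}
If $(X,D)$ is a compactified ball quotient of dimension $n$, then $|m(K_X+D)|$ embeds $X\setminus D$ for $m\geq 2(n+1)^3$.
\end{theorem}

The dimension enters such a bound twice. One first finds a free multiple, as in the theorem of Angehrn and Siu \cite{AS}, and then loses another factor of about $n$ in passing from freeness to very ampleness. The first step has been improved recently: Han \cite{Han} proved a linear bound for Fujita's freeness conjecture, and a proof of the conjecture itself is given in the preprint \cite{OAI}. For compact quotients this makes $(n+2)K_X$ free, and leads to a quadratic bound for very ampleness. We remove the dimension from both steps and answer Question \ref{q}.

\begin{theorem}\label{main}
Let $(X,D)$ be a compactified ball quotient of any dimension. Then $|m(K_X+D)|$ is base point free for $m\geq5$, and it embeds $X\setminus D$ for $m\geq10$. In particular $10K_X$ is very ample on every compact complex hyperbolic manifold.
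\end{theorem}

The proof also treats higher jets, and it gives smaller constants in two cases.

\begin{theorem}\label{jets}
Let $(X,D)$ be a compactified ball quotient of dimension $n$, let $H=K_X+D$ and let $m_0=5$.
\begin{enumerate}
\item The system $|mH|$ is base point free for $m\geq m_0$, and it embeds $X\setminus D$ for $m\geq2m_0$.
\item If $x_1,\dots,x_r\in X\setminus D$ are distinct, $k_1,\dots,k_r$ are positive integers and $m\geq m_0\sum k_i$, then
\[
H^0(X,\oo_X(mH-D))\longrightarrow\bigoplus_{i=1}^r\oo_X(mH)\otimes\oo_X/\mm_{x_i}^{k_i}
\]
is surjective.
\end{enumerate}
Both statements hold with $m_0=4$ if $n$ is larger than an absolute constant. They hold with $m_0=3$ if $H$ is numerically equivalent to $n+1$ times a Cartier divisor.
\end{theorem}

Our starting point is the rational class $H/(n+1)$. We cannot assume it to be integral, since $\Gamma$ need not lift to $\SU(n,1)$. Nevertheless, Newton's identities show that its degree on any subvariety not contained in $D$ is at least $1/(n+1)$, whatever the dimension of the subvariety. In Section 2 we use Han's multiplicity estimate to show that such a denominator adds only a linear term to the cost of creating an isolated non-klt point. In Section 3 we interpolate along a whole $\Gamma$-orbit in the ball and form Poincar\'e series. In this way the passage from freeness to very ampleness costs a factor of two. Section 4 contains the degree bound and the proofs of the theorems.

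\section{Isolated non-klt points}
In this section $X$ is a smooth complex projective variety of dimension $n\geq2$ and $x\in X$ is a closed point. For an effective $\qq$-divisor $\Delta$, the locus $\nklt(X,\Delta)$ is the zero set of the multiplier ideal $\jj(X,\Delta)$. Our reference for these notions is \cite{Laz}.

\begin{definition}
Suppose that $(X,\Delta)$ is log canonical at $x$. We write $W_x(\Delta)$ for its minimal log canonical center through $x$, and set
\[
b_x(\Delta):=\lct_x((X,\Delta);\mm_x).
\]
For $\Delta=0$ we put $W_x(0)=X$, and we have $b_x(0)=n$.
\end{definition}

We need two known results. The first is Helmke's inductive procedure \cite{Hel}. In this form it is Proposition 3.2 and Remark 3.3 in \cite{GL}; see also the introduction of \cite{Han}.

\begin{theorem}[Helmke, Ghidelli--Lacini]\label{cut}
Let $L$ be an ample $\qq$-divisor and let $\epsilon>0$. There are effective $\qq$-divisors $0=\Delta_0\leq\Delta_1\leq\dots\leq\Delta_k$, log canonical at $x$, with the following properties. Put $W_i=W_x(\Delta_i)$, $d_i=\dim W_i$ and $b_i=b_x(\Delta_i)$. Then
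\begin{enumerate}
\item $X=W_0\supsetneq W_1\supsetneq\dots\supsetneq W_k=\{x\}$;
\item $n=b_0\geq b_1\geq\dots\geq b_k=0$;
\item $\Delta_{i+1}-\Delta_i\sim_\qq t_iL$, where
\[
t_i\leq(b_i-b_{i+1}+\epsilon)\left(\frac{\mult_xW_i}{L^{d_i}\cdot W_i}\right)^{1/d_i}.
\]
\end{enumerate}
\end{theorem}

The second bounds the multiplicities which appear in (3). Part (1) below is Theorem 4.3 in \cite{Hel} and part (2) is Theorem 1.4 in \cite{Han}.

\begin{theorem}[Helmke, Han]\label{mult}
Let $(X,\Delta)$ be log canonical but not klt at $x$. Suppose that $W=W_x(\Delta)$ has dimension $d>0$ and embedding dimension $d+c$ at $x$. Put $b=b_x(\Delta)$ and $a=(d-b)/2$. Then $0<b\leq d$ and
\begin{enumerate}
\item $\mult_xW\leq\binom{d+c-\lceil b\rceil}{c}$;
\item $\mult_xW\leq (a+c)^{a+c}/(a^ac^c)$, with the convention $0^0=1$.
\end{enumerate}
\end{theorem}

We isolate the calculus that we will use. Let $u_n>1/2$ be defined by $2\sinh u_n=n+1$, and set
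\[
I_n:=\int_{1/2}^{u_n}\frac{2\cosh\theta}{\theta}\,d\theta,\qquad
J:=2\sinh\tfrac12-\int_{1/2}^\infty\frac{2\cosh\theta\,\log(1-e^{-2\theta})}{\theta}\,d\theta .
\]

\begin{lemma}\label{calc}
We have $J<1.95$ and $I_n\log(n+1)<2(n+1)$. Moreover $I_n\log(n+1)/(n+1)$ tends to $1$ as $n\to\infty$.
\end{lemma}
\begin{proof}
Expanding the logarithm gives
\[
-2\cosh\theta\,\log(1-e^{-2\theta})=e^{-\theta}+\sum_{k\geq1}\frac{2k+1}{k(k+1)}e^{-(2k+1)\theta}.
\]
In the terms of the sum we use $1/\theta\leq2$. Since $\sum_{k\geq2}\frac{2}{k(k+1)}=1$, we get
\begin{align*}
J&\leq2\sinh\tfrac12+\int_{1/2}^\infty\frac{e^{-\theta}}{\theta}\,d\theta+\sum_{k\geq1}\frac{2e^{-k-1/2}}{k(k+1)}\\
&<1.043+0.560+e^{-3/2}+e^{-5/2}<1.95 .
\end{align*}
Here the exponential integral has the value $0.5597\ldots$.

Write $u=u_n$. Integrating the power series of $\cosh$, we find
\[
I_n\leq2\log(2u)+\sum_{k\geq1}\frac1k\,\frac{u^{2k}}{(2k)!},
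\qquad\text{while}\qquad
\frac{4\sinh u}{u}=4+\sum_{k\geq1}\frac4{2k+1}\,\frac{u^{2k}}{(2k)!}.
\]
Each term of the second series exceeds the corresponding term of the first, and for $k=1$ the difference is $u^2/6$. Also
\[
2\log(2u)=\log24+\log(u^2/6)<4+u^2/6 .
\]
Hence $I_n<4\sinh u/u=2(n+1)/u$. As $u>\log(n+1)$, the second inequality follows. Finally, l'H\^opital's rule gives $I_n\sim2\sinh u_n/u_n$, and $u_n\sim\log(n+1)$.
\end{proof}

For $\nu=1$ the next statement is contained in \cite{Han}, with the better constant $1.776\ldots$ in place of $1.95$. We follow Han's method and keep track of the denominator.

\begin{proposition}\label{isolated}
Let $L$ be an ample $\qq$-divisor and let $1\leq\nu\leq n+1$. Assume that
\[
L^{\dim Z}\cdot Z\geq1/\nu
\]
for every positive-dimensional irreducible subvariety $Z\subseteq X$ through $x$. Then there is an effective $\qq$-divisor $\Delta\sim_\qq tL$ with
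\[
0<t<1.95\,n+I_n\log\nu
\]
such that $x$ is an isolated point of $\nklt(X,\Delta)$.
\end{proposition}
\begin{proof}
Apply Theorem \ref{cut}, and for $0\leq i<k$ put $F_i=(\nu\mult_xW_i)^{1/d_i}$. By hypothesis $t_i\leq(b_i-b_{i+1}+\epsilon)F_i$. The binomial coefficient in Theorem \ref{mult}(1) equals $\binom{d+c-\lceil b\rceil}{d-\lceil b\rceil}$, which is at most $n^{d-1}$. Thus
\begin{equation}\label{Fmax}
F_i\leq n+1 .
\end{equation}

Fix $\theta>0$ and put $z=e^{-2\theta}$. The maximum of $y^a(1-y)^c$ on $[0,1]$ is $a^ac^c/(a+c)^{a+c}$, and $c\leq n-d$. Therefore Theorem \ref{mult}(2) gives
\[
\mult_xW_i\leq z^{-(d_i-b_i)/2}(1-z)^{d_i-n}=e^{-\theta b_i}(1-z)^{-n}(2\sinh\theta)^{d_i}.
\]
This and \eqref{Fmax} also hold for $i=0$, where the multiplicity is $1$ and $b_0=d_0=n$. It follows that
\begin{equation}\label{level}
F_i>2\sinh\theta\quad\Longrightarrow\quad b_i<\beta(\theta):=\frac{\log\nu-n\log(1-e^{-2\theta})}{\theta}.
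\end{equation}

For $T\geq0$ let $\ell(T)$ be the sum of $b_i-b_{i+1}$ over the indices with $F_i>T$. The intervals $(b_{i+1},b_i]$ are disjoint and lie in $(0,n]$. Hence $\ell(T)\leq n$, and $\ell(2\sinh\theta)\leq\beta(\theta)$ by \eqref{level}. By \eqref{Fmax} we have $\ell(T)=0$ for $T\geq n+1$. Consequently
\begin{align*}
\sum_{i<k}(b_i-b_{i+1})F_i=\int_0^{n+1}\ell(T)\,dT
&\leq2n\sinh\tfrac12+\int_{1/2}^{u_n}\beta(\theta)\,2\cosh\theta\,d\theta\\
&\leq nJ+I_n\log\nu .
\end{align*}
So $\Delta_k\sim_\qq t'L$ with $t'\leq nJ+I_n\log\nu+\epsilon n(n+1)$. For small $\epsilon$, Lemma \ref{calc} shows that $t'<1.95\,n+I_n\log\nu$.

It remains to isolate $x$. Let $E$ be a log canonical place of $(X,\Delta_k)$ with center $x$, and let $\alpha$ be its log discrepancy with respect to $(X,0)$. Choose $p$ with $pL$ very ample, an integer $l>\alpha$, and general members $G_1,\dots,G_l$ of $|pL|$ through $x$. Put $G=\frac\alpha l\sum G_j$. By Bertini's theorem $(X,G)$ is klt away from $x$, and $G$ has order at least $\alpha$ along $E$. For rational $0<\eta<1$ set
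\[
\Delta=(1-\eta)\Delta_k+\eta G .
\]
Then $(X,\Delta)$ is klt on a punctured neighbourhood of $x$, and the log discrepancy of $E$ with respect to it is at most zero. For small $\eta$ the required bound on $t$ still holds.
\end{proof}

\section{Poincar\'e series}
From now on $(X,D)$ is a compactified ball quotient, $H=K_X+D$, and $\pi:\bb^n\to X\setminus D$ is the covering map. By \cite{DD}, the divisor $H-\epsilon D$ is ample for all small rational $\epsilon>0$. In particular $H$ is nef and big.

Let $h$ be the $\PU(n,1)$-invariant metric on $K_{\bb^n}$ and let $\omega=i\Theta(h)$ be its curvature form, a multiple of the Bergman metric. We recall the shape of $h$ near the boundary, see \cite{Mok}. Around a point of $D$ there are coordinates $(q,w_1,\dots,w_{n-1})$ with $D=\{q=0\}$ in which the frame $e=\frac{dq}{q}\wedge dw_1\wedge\dots\wedge dw_{n-1}$ of $\oo_X(H)$ satisfies
\begin{equation}\label{cusp}
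|e|_h^2=c_1\left(-\log|q|-|w|^2\right)^{n+1},\qquad
\omega^n=c_2\,\frac{i^{n^2}e\wedge\bar e}{|e|_h^2},
\end{equation}
for some positive constants $c_1$ and $c_2$.

\begin{definition}\label{defs}
Let $s$ be a positive integer. We say that $sH$ \emph{isolates points} if for every $x\in X\setminus D$ there are a rational number $t<s$ and an effective $\qq$-divisor $\Delta\sim_\qq tH$ such that $D\subseteq\supp\Delta$ and $x$ is an isolated point of $\nklt(X,\Delta)$.
\end{definition}

Let $A^p_m$ be the space of holomorphic sections $f$ of $K_{\bb^n}^{\otimes m}$ with $\|f\|_p^p:=\int_{\bb^n}|f|^p\omega^n<\infty$. Pointwise norms are taken with respect to $h$. We use three standard facts, see for instance \cite{Kol}. They follow from the mean value inequality, the invariance of $h$ and $\omega$, and the fact that every point has a neighbourhood with pairwise disjoint $\Gamma$-translates.
\begin{enumerate}
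\item[(a)] For $f\in A^2_m$ we have $\sup|f|\leq C\|f\|_2$, with $C$ independent of $f$.
\item[(b)] For $f\in A^2_m$ and $x\in X\setminus D$ we have $\sum_{y\in\pi^{-1}(x)}|f(y)|^2<\infty$.
\item[(c)] For $f\in A^1_m$ the Poincar\'e series $P(f)=\sum_{\gamma\in\Gamma}\gamma^*f$ converges locally uniformly, and defines an integrable section of $\oo_X(mH)$ on $X\setminus D$.
\end{enumerate}

\begin{lemma}\label{extend}
If $m\geq2$ and $f\in A^1_m$, then $P(f)$ extends to an element of $H^0(X,\oo_X(mH-D))$.
\end{lemma}
\begin{proof}
Near a point of $D$ write $P(f)=g\,e^{\otimes m}$ with $g=\sum_{j\in\mathbb Z}g_j(w)q^j$. By (c) and \eqref{cusp}, the function $|g||q|^{-2}$ is integrable for the Lebesgue measure. The mean of $|g|$ on the circle $|q|=\rho$ is at least $|g_j(w)|\rho^j$, and $\int_0\rho^{j-1}d\rho$ diverges for $j\leq0$. Hence $g_j=0$ for $j\leq0$.
\end{proof}

An isolated non-klt point on $X$ allows us to prescribe values on an entire fiber of $\pi$.

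\begin{proposition}\label{interp}
Suppose that $sH$ isolates points. Let $m\geq s+1$ and $x\in X\setminus D$. There is a constant $C$ such that, for any square summable family of vectors $v_y\in K_{\bb^n,y}^{\otimes m}$ indexed by $y\in\pi^{-1}(x)$, there is $f\in A^2_m$ with
\[
f(y)=v_y\ \text{ for all }y\in\pi^{-1}(x),\qquad\|f\|_2^2\leq C\sum_y|v_y|^2 .
\]
\end{proposition}
\begin{proof}
Let $\Delta\sim_\qq tH$ be as in Definition \ref{defs}. For sufficiently divisible $p$, write $p\Delta$ as the divisor of a section $\sigma$ of $\oo_X(ptH)$, and put $\varphi=\frac1p\log|\pi^*\sigma|^2$. This is a $\Gamma$-invariant function with $i\partial\bar\partial\varphi\geq-t\omega$. It is bounded above by \eqref{cusp}, because $\sigma$ vanishes on $D$. The function $e^{-\varphi}$ is not integrable near any point of $\pi^{-1}(x)$.

Fix $y_0\in\pi^{-1}(x)$. Choose a neighbourhood $U$ of $y_0$ with pairwise disjoint $\Gamma$-translates such that $e^{-\varphi}$ is locally integrable on $U\setminus\{y_0\}$. Let $g_0$ be a smooth section of $K_{\bb^n}^{\otimes m}$ with compact support in $U$, holomorphic near $y_0$, and with $|g_0(y_0)|=1$. Let
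\[
g=\sum_{\gamma\in\Gamma}a_\gamma\,\gamma^*g_0,
\]
where the scalars $a_\gamma$ are chosen so that $g(y)=v_y$ on $\pi^{-1}(x)$. The supports of the terms are disjoint, so
\[
\int|g|^2\omega^n=C_1\sum|v_y|^2,\qquad\int|\bar\partial g|^2e^{-\varphi}\omega^n=C_2\sum|v_y|^2,
\]
where $C_1$ and $C_2$ are the corresponding integrals for $g_0$. They are finite because $\bar\partial g_0$ has compact support in $U\setminus\{y_0\}$.

We view $\bar\partial g$ as an $(n,1)$-form with values in $K_{\bb^n}^{\otimes(m-1)}$. On this bundle the singular metric $h^{m-1}e^{-\varphi}$ has curvature at least $(m-1-t)\omega$, and $m-1-t>0$. By H\"ormander's estimate on the Stein manifold $\bb^n$, see Corollary 5.3 in \cite{Dem}, there is $u$ with $\bar\partial u=\bar\partial g$ and
\[
\int|u|^2e^{-\varphi}\omega^n\leq C_3\sum|v_y|^2 .
\]
Near a point of $\pi^{-1}(x)$ the section $u$ is holomorphic and $e^{-\varphi}$ is not integrable, so $u$ vanishes at that point. Since $\varphi$ is bounded above, $f=g-u$ has the required properties.
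\end{proof}

\begin{corollary}\label{peak}
Suppose that $sH$ isolates points. Let $m\geq s+1$, $y_1\in\bb^n$ and $x\in X\setminus D$. Then there is $f\in A^2_m$ with $f(y_1)\neq0$ which vanishes at all but finitely many points of $\pi^{-1}(x)$.
\end{corollary}
\begin{proof}
Proposition \ref{interp}, applied to $\pi(y_1)$, gives $f_0\in A^2_m$ with $f_0(y_1)\neq0$. Let $S\subset\pi^{-1}(x)$ be finite. By (b) and Proposition \ref{interp} there is $f_S\in A^2_m$ which agrees with $f_0$ on $\pi^{-1}(x)\setminus S$ and satisfies
\[
\|f_S\|_2^2\leq C\sum_{y\in\pi^{-1}(x)\setminus S}|f_0(y)|^2 .
\]
For large $S$ the right side is as small as we wish, so $|f_S(y_1)|<|f_0(y_1)|$ by (a). Take $f=f_0-f_S$.
\end{proof}

We now form Poincar\'e series of products of $L^2$ sections, a device used by Gromov \cite{Gro} and Koll\'ar \cite{Kol}. We arrange that only one term of the series contributes to the jets under consideration.

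\begin{proposition}\label{sep}
Suppose that $sH$ isolates points. Let $x_1,\dots,x_r\in X\setminus D$ be distinct, let $k_1,\dots,k_r$ be positive integers with sum $k$, and let $m\geq(s+1)k$. Then
\[
H^0(X,\oo_X(mH-D))\longrightarrow\bigoplus_{i=1}^r\oo_X(mH)\otimes\oo_X/\mm_{x_i}^{k_i}
\]
is surjective.
\end{proposition}
\begin{proof}
Suppose first that $k=1$, and take $\Delta\sim_\qq tH$ as in Definition \ref{defs} for the point $x_1$. We have $mH-D=K_X+(m-1)H$, and $(m-1-t)H$ is nef and big. Nadel vanishing gives
\[
H^1(X,\oo_X(mH-D)\otimes\jj(X,\Delta))=0 .
\]
As $x_1$ is isolated in the zero scheme of $\jj(X,\Delta)$, some section of $\oo_X(mH-D)$ does not vanish at $x_1$.

Now let $k\geq2$. By symmetry and linearity it suffices to find a section with a given jet at $x_1$ and with zero jets at $x_2,\dots,x_r$. Fix $y_1\in\pi^{-1}(x_1)$. Write $m$ as a sum of $k$ integers $m_{ij}\geq s+1$, with $1\leq i\leq r$ and $1\leq j\leq k_i$. By Corollary \ref{peak} there are $f_{ij}\in A^2_{m_{ij}}$ such that $f_{ij}(y_1)\neq0$ and $f_{ij}$ vanishes at all but finitely many points of $\pi^{-1}(x_i)$. Put
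\[
f=\prod_{i,j}f_{ij}.
\]
There are at least two factors, and each is both square integrable and bounded. So $f\in A^1_m$. Moreover $f(y_1)\neq0$, and $f$ vanishes to order at least $k_i$ at every point of $\pi^{-1}(x_i)$ outside a finite set $S_i$.

By Hermite interpolation there is a polynomial $Q$ on $\mathbb C^n$ such that $Qf$ has the given jet modulo $\mm_{y_1}^{k_1}$, and such that $Q$ vanishes to order at least $k_i$ on $S_i\setminus\{y_1\}$ for each $i$. Since $Q$ is bounded on the ball, $Qf\in A^1_m$. By Lemma \ref{extend}, $P(Qf)$ is a section of $\oo_X(mH-D)$. Its jets can be computed term by term, by (c). For every $i$, the section $Qf$ vanishes to order at least $k_i$ at all points of $\pi^{-1}(x_i)\setminus\{y_1\}$. Hence $P(Qf)$ has the given jet at $x_1$ and zero jets at the other points.
\end{proof}

\section{Ball quotients}
It remains to show that a fixed multiple of $H$ isolates points. The degree bound needed for Proposition \ref{isolated} comes from Hirzebruch--Mumford proportionality.

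\begin{proposition}\label{degree}
Let $Z\subseteq X$ be an irreducible subvariety of dimension $d\geq1$ not contained in $D$. Then $H^d\cdot Z$ is a positive integer multiple of $(n+1)^{d-1}$.
\end{proposition}
\begin{proof}
The metric $\omega$ has constant holomorphic sectional curvature. Therefore the Chern forms of the cotangent bundle of $X\setminus D$ satisfy
\[
c_j=\binom{n+1}{j}\left(\frac{c_1}{n+1}\right)^j
\]
pointwise. By Theorem 3.1 in \cite{Mum}, the induced metrics on $\Omega^1_X(\log D)$ and $\oo_X(H)$ are good in the sense of Mumford. That theorem is stated for arithmetic groups, but goodness is a local condition along $D$ and the local model \eqref{cusp} is the same for all $\Gamma$. By Theorem 1.4 in \cite{Mum}, the Chern forms of a good metric represent the Chern classes of the extended bundle. We apply this to $\Omega^1_X(\log D)$ and to $\oo_X(H)^{\oplus j}$, whose $j$-th Chern form is $c_1^j$. With $\lambda=H/(n+1)$ we obtain
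\[
c\bigl(\Omega^1_X(\log D)\bigr)=(1+\lambda)^{n+1}\quad\text{in }H^*(X,\qq).
\]

By Newton's identities, the $d$-th power sum is a polynomial with integer coefficients in the first $d$ elementary symmetric functions. Evaluating this polynomial on the Chern classes of $\Omega^1_X(\log D)$ gives an integral class. By the formula above, its image in rational cohomology is $(n+1)\lambda^d$. Hence
\[
(n+1)\lambda^d\cdot Z=\frac{H^d\cdot Z}{(n+1)^{d-1}}
\]
is an integer. Finally $H=(H-\epsilon D)+\epsilon D$ and $Z\not\subseteq D$, so the nef divisor $H|_Z$ is big. Thus this integer is positive.
\end{proof}

\begin{corollary}\label{four}
The divisor $4H$ isolates points. So does $3H$ if $n$ is larger than an absolute constant, and so does $2H$ if $H$ is numerically equivalent to $n+1$ times a Cartier divisor.
\end{corollary}
\begin{proof}
Fix a rational $\epsilon>0$ with $H-\epsilon D$ ample, put $\delta=1/100$, and consider the ample $\qq$-divisor
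\[
L=\frac{H+\delta(H-\epsilon D)}{n+1}.
\]
Let $x\in X\setminus D$. Since $H$ is nef, Proposition \ref{degree} gives
\[
L^d\cdot Z\geq\frac{H^d\cdot Z}{(n+1)^d}\geq\frac1{n+1}
\]
for every irreducible $Z$ of dimension $d\geq1$ through $x$. Apply Proposition \ref{isolated} with $\nu=n+1$. By Lemma \ref{calc} we obtain an effective $\Delta'\sim_\qq t'L$ with $0<t'<3.95(n+1)$ such that $x$ is isolated in $\nklt(X,\Delta')$. Put
\[
\Delta=\Delta'+\frac{t'\delta\epsilon}{n+1}D\sim_\qq tH,\qquad t=\frac{(1+\delta)t'}{n+1}.
\]
Then $D\subseteq\supp\Delta$, the divisors $\Delta$ and $\Delta'$ agree near $x$, and $t<1.01\cdot3.95<4$.

For large $n$, the last assertion of Lemma \ref{calc} gives $t'<2.96(n+1)$, and so $t<3$. If $H/(n+1)$ is numerically equivalent to a Cartier divisor, we may take $\nu=1$. Then $t'<1.95\,n$, and so $t<2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{jets}]
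Theorem \ref{main} is part (1) of Theorem \ref{jets} with $m_0=5$. In each of the three cases of Theorem \ref{jets}, the divisor $(m_0-1)H$ isolates points by Corollary \ref{four}. Hence part (2) follows from Proposition \ref{sep}.

Let $m\geq m_0$. By part (2), the sections of $\oo_X(mH-D)$ have no common zero on $X\setminus D$. The components of $D$ are abelian varieties, so $\oo_X(H)|_D\cong\oo_D$ by adjunction. Kawamata--Viehweg vanishing gives $H^1(X,\oo_X(K_X+(m-1)H))=0$, and therefore
\[
H^0(X,\oo_X(mH))\longrightarrow H^0(D,\oo_D)
\]
is surjective. Thus $|mH|$ is base point free and defines a morphism $\phi:X\to\pp^N$.

Let $\Lambda\subset\pp^N$ be the linear subspace cut out by $H^0(X,\oo_X(mH-D))$. Then $\phi^{-1}(\Lambda)=D$ as sets, so $X\setminus D\to\pp^N\setminus\Lambda$ is proper. If $m\geq2m_0$, this map separates points and tangent vectors by part (2). It is then a closed embedding.
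\end{proof}

We do not claim that the constants $5$ and $10$ are optimal. Neither can be replaced by $1$, since fake projective planes have no canonical sections. This leaves the following problem.

\begin{question}
What is the least $m$ such that $mK_X$ is very ample on every compact complex hyperbolic manifold of dimension at least two? Is it equal to $2$?
\end{question}

\end{document}
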